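\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\tv}{d_{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Diffusions and their invariant distributions in high dimension:\\
Simulation from a nearly linear number of scalar drift evaluations}
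\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The paper studies the cost of simulating a $d$-dimensional diffusion with Lipschitz drift and constant nondegenerate noise. For every strongly dissipative Lipschitz drift, a sample within total variation distance $\vep$ of the invariant distribution is produced by evaluating each component of the drift only $\mathrm{polylog}(d/\vep)$ times, at a fixed condition number. No gradient structure, sparsity or further smoothness is assumed. Without dissipativity, and for drifts of norm $O(\sqrt d)$, the law of the whole path on $[0,T]$ is reproduced to the same accuracy from $dT\,\mathrm{polylog}(dT/\vep)$ scalar measurements of the drift. Both counts are optimal up to logarithmic factors. The proofs rest on an exact implementation of a very fine Euler scheme that skips almost all of its evaluations, and on a dimension-free bound for the time increments of Lipschitz observables of a nonreversible diffusion at equilibrium.\\

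\noindent{\bf AMS 2020 subject classifications:} 60H10, 60H35, 60J60, 65C30, 65Y20.\\

\noindent{\bf Keywords:} invariant distributions, nonreversible diffusions, Euler approximation, query complexity, high-accuracy sampling, sector condition.
\end{abstract}

\section{Introduction.}
Let $X$ solve the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
X(t)=x_0+\int_0^t b(X(s))\,ds+\sigma B(t),\qquad x_0\in\R^d,
\end{equation}
in which $B$ is a standard Brownian motion, $\sigma$ is a constant matrix and $b$ is Lipschitz. With $a=\sigma\sigma^T$, its generator is
\[
\LL g=\sum_i b_i\,\partial_i g+\frac12\sum_{ij}a_{ij}\,\partial_{ij}g .
\]
Suppose that $X$ is ergodic and that its invariant distribution $\pi$ is wanted. Unless the diffusion is reversible, there is usually no formula for the density of $\pi$, even up to a constant, and for large $d$ the equation $\LL^*\pi=0$ cannot be solved on a grid. One therefore simulates \eqref{SDE} for a long time $T$ and reads $\pi$ off the trajectory. The standard tool is the Euler scheme
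\[
Z_{k+1}=Z_k+h\,b(Z_k)+\sigma\big(B((k+1)h)-B(kh)\big).
\]
It evaluates each of the $d$ components of $b$ a total of $T/h$ times, so its efficiency is decided by how small $h$ has to be.

This question goes back to Talay \cite{Tal}; see also \cite{LP,MST}. Our starting point is the work of Ganguly and Sundar \cite{GS}, who proved a central limit theorem (CLT) and a moderate deviation principle (MDP) for the ergodic averages of the scheme. For Lipschitz coefficients they require $hT\to0$, that is, many more than $T^2$ steps. Smoothness and multilevel extrapolation reduce the cost for a fixed equation \cite{PP}. In high dimension there is a second difficulty, because the bias grows with $d$ \cite{DE}. For example, Girsanov's theorem places the Euler path within total variation distance $\vep$ of the diffusion when $h$ is of order $\vep^2/(dT)$, which amounts to $d^2T^2/\vep^2$ component evaluations. On the other hand, $d$ evaluations are enough to look at every component once. We ask how much of this gap is real.

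Much is known when $b=-\nabla V$ and $\pi$ is the Gibbs distribution of a smooth strongly convex $V$. Randomized and Poisson midpoint methods \cite{SL,KN,SN} lower the powers of $d$ and $1/\vep$. Chen, Chewi, Rakhlin and Zhang \cite{CCRZ} use rejection on path space to reach accuracy $\vep$ with $d^{1/3}\,\mathrm{polylog}(d/\vep)$ full gradients, hence about $d^{4/3}$ scalars, and they name the simulation of general SDEs as a direction for further work. The preprint \cite{OAI} reaches a fixed accuracy with $d^{o(1)}$ full gradients, with unrestricted computation between queries. The Gibbs sampler needs a nearly linear number of one-dimensional updates \cite{ALZ}. The last three results exploit the explicit form of $\pi$. For general drifts there are exact samplers, beginning with \cite{BR} in dimension one and extended to several dimensions in \cite{BZ,BJL}. To our knowledge, no count that is nearly linear in $d$ has been obtained for general Lipschitz drifts, either for the invariant distribution or for the path.

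We show that the gap can be closed up to logarithms. If $b$ is Lipschitz and strongly dissipative with condition number $\kappa$, then $\pi$ can be sampled to accuracy $\vep$, from a deterministic starting point, with $\kappa^2\,\mathrm{polylog}(\kappa d/\vep)$ evaluations of each component (Theorem \ref{th:inv}). When the drift is computed component by component and the noise is diagonal, the whole running time is that of $\kappa^2\,\mathrm{polylog}(\kappa d/\vep)$ Euler steps. For drifts that are merely Lipschitz and of norm $O(\sqrt d)$, the path on $[0,T]$ can be sampled from $dT\,\mathrm{polylog}(dT/\vep)$ numbers of the form $\ip{v}{b(x)}$ (Theorem \ref{th:path}). Theorem \ref{th:lb} gives the matching lower bounds.

The mechanism is as follows. Write the drift of a very fine Euler scheme as a telescoping sum over dyadic time scales, and give each scale its own share of the Brownian noise. At scale $\delta$, the correction to one component should have size $\delta^{1/2}$, and it acts for a time $\delta$. It thus moves a Gaussian increment of size $\delta^{1/2}$ by $\delta^{3/2}$, which changes the law of the increment by about $\delta$ in total variation. The increment can then be drawn \emph{exactly} while the correction is computed only with probability about $\delta$. There are $1/\delta$ increments per unit time, so every scale costs the same, however fine it is. It matters that different components are evaluated at different times: the same argument applied to the whole vector loses a factor $\sqrt d$.

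The size $\delta^{1/2}$ is correct only on average over the components. The diffusion moves a distance $\sqrt{d\delta}$ in time $\delta$, and a single unknown component of $b$ can change by as much. Away from equilibrium this is a true obstruction, and it forces order $d^{4/3}$ component evaluations (Theorem \ref{th:lb}-(iii)). We prove that the obstruction vanishes at equilibrium, where every Lipschitz observable has sub-Gaussian increments of order $\delta^{1/2}$, uniformly in $d$ (Theorem \ref{th:incr}). A correction at one random time per block then brings the scheme to equilibrium.

Several ingredients are borrowed. Telescoping over step sizes and selecting levels at random come from multilevel Monte Carlo \cite{Gil,RG}, and Jacot \cite{Jac} selects levels of a drift approximation at random inside an Euler scheme. Hiding the error of a randomized drift in the Brownian noise, there approximately, is the idea behind \cite{KN,SN}. Extracting a common part from a family of laws is the splitting device of \cite{Num,MG}, and evaluating a coefficient only when a random test requires it is familiar from \cite{BR}. The correction at a random time is a form of the randomized midpoint rule \cite{SL}.

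Section \ref{sec:frame} states the results and defines the approximating process, and Section \ref{sec:sim} simulates it. The equilibrium estimates are in Section \ref{sec:est}. Upper and lower bounds are proved in Sections \ref{sec:ub} and \ref{sec:lb}, and two technical lemmas are placed in the Appendix.\\

\noindent{\em Notation:} $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a matrix, and $(Db)_{ij}=\partial_jb_i$. We write $\NN(m,v)$ for the Gaussian law with mean $m$ and variance $v$, and $\tv(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. The semigroup of \eqref{SDE} is $P_t$. The space $C_b^\infty$ consists of the smooth functions that are bounded together with all their derivatives. The letter $C$ denotes a constant that may change between occurrences and depends only on the number $\lambda$ of Condition \ref{c:noise}.

\section{Mathematical framework and preliminaries}\label{sec:frame}
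\subsection{Formulation and main results}
The following condition is in force throughout. Its lower bound is a normalization, obtained by rescaling space.

\begin{condition}\label{c:noise}
There is $\lambda\ge1$ such that $\|y\|^2\le\ip{y}{ay}\le\lambda\|y\|^2$ for all $y\in\R^d$.
\end{condition}

An algorithm knows $\sigma$, $x_0$ and the constants in the hypotheses, and it may use randomness. It learns about $b$ through \emph{scalar evaluations}: it chooses $x,v\in\R^d$ and receives $\ip{v}{b(x)}$. A \emph{component evaluation} is the special case in which it receives $b_i(x)$. We say that an algorithm samples a path if it can return the values of that path at any requested times within its stated number of evaluations.

\begin{condition}\label{c:diss}
There are constants $0<\gamma\le L$ such that for all $x,y\in\R^d$
\[
\|b(x)-b(y)\|\le L\|x-y\|,\qquad \ip{x-y}{b(x)-b(y)}\le-\gamma\|x-y\|^2 .
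\]
We set $\kappa=L/\gamma$.
\end{condition}

Under Condition \ref{c:diss}, two solutions driven by the same noise approach each other at rate $\gamma$. It is standard that there is then a unique invariant distribution $\pi$, and that $\pi$ has moments of all orders. The solution with initial law $\pi$ is called stationary. The next theorem is our main result.

\begin{theorem}\label{th:inv}
Assume Condition \ref{c:diss}. Let $x_0\in\R^d$, $T\ge0$ and $\vep\in(0,1/2)$, and put
\[
\bar d=d+\|b(x_0)\|^2/\gamma,\qquad \ell=\ln\big(2\kappa\bar d(1+\gamma T)/\vep\big).
\]
There is an algorithm which, started at $x_0$, samples a path on $[0,T]$ whose law is within total variation distance $\vep$ of the law of the stationary solution. It uses only component evaluations, and it evaluates each component on average at most
\begin{equation}\label{count}
C\kappa^2\big(\ell^4+\gamma T\ell^2\big)
\end{equation}
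times. In particular, for $T=0$ it samples $\pi$ to accuracy $\vep$ from $C\kappa^2d\,\ell^4$ component evaluations on average.
\end{theorem}

For ergodic averages, inhomogeneous ones included, this yields a Gaussian deviation bound with no discretization bias in the centering.

\begin{corollary}\label{cor:avg}
Let $Z$ be the path of Theorem \ref{th:inv} with $T=n/\gamma$, and let $f_1,\dots,f_n:\R^d\to\R$ be $1$-Lipschitz. Then for all $u>0$
\[
\PP\Big(\Big|\frac1n\sum_{k=1}^n\big(f_k(Z(k/\gamma))-\pi(f_k)\big)\Big|>u\Big)\le 2\exp\Big(-\frac{n\gamma u^2}{4\lambda}\Big)+\vep .
\]
\end{corollary}

We now drop dissipativity. Let $|x|_*$ stand for one of the two norms $\|x\|/\sqrt d$ and $\max_i|x_i|$.

\begin{theorem}\label{th:path}
Let $T>0$ and $\vep\in(0,1/2)$. Let $b$ be Borel and locally bounded, and let $X$ be a solution of \eqref{SDE} on $[0,T]$. Suppose that, with probability at least $1-\vep/4$, $X$ stays in a closed set on which
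\[
|b(x)-b(y)|_*\le L|x-y|_*,\qquad |b(x)|_*\le R,
\]
where $L,R>0$. Put $m=\lceil T(L+(LR)^{2/3})\rceil$ and $\ell=\ln(2dm/\vep)$. Then a path whose law is within total variation distance $\vep$ of the law of $X$ can be sampled with, on average,
\begin{enumerate}[(a)]
\item at most $Cdm\,\ell^{5/2}$ scalar evaluations, if $|x|_*=\|x\|/\sqrt d$;
\item at most $Cm\,\ell^2$ evaluations of each component, if $|x|_*=\max_i|x_i|$.
\end{enumerate}
\end{theorem}

The next corollary covers every Lipschitz drift that satisfies the recurrence condition of \cite{GS} with exponent $\alpha=1$.

\begin{corollary}\label{cor:rec}
Let $x_0=0$, let $b$ be $L$-Lipschitz, and suppose that $\ip{x}{b(x)}\le Ad-\gamma\|x\|^2$ for all $x$, where $A\ge1$ and $0<\gamma\le L$. Put $\kappa=L/\gamma$. Then $X$ can be sampled on $[0,T]$ to accuracy $\vep\in(0,1/2)$ in total variation with, on average, at most
\[
C\,d\,(1+LT)(\kappa A)^{1/3}\ln^3\big(2d\kappa A(1+LT)/\vep\big)
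\]
scalar evaluations. If $\tv(P_T(0,\cdot),\pi)\le\vep$, the endpoint samples $\pi$ to accuracy $2\vep$.
\end{corollary}

The algorithms that use component evaluations also need little other work. We charge unit cost for an arithmetic operation, for an elementary function, and for a uniform or Gaussian random variable.

\begin{assumption}\label{a:cost}
The matrix $a$ is diagonal, and $b_i(x)$ can be computed in $c_i\ge1$ operations, where reading a coordinate of $x$ counts as one.
\end{assumption}

\begin{corollary}\label{cor:time}
Under Assumption \ref{a:cost}, the expected running time in Theorem \ref{th:inv} and in Theorem \ref{th:path}-(b) is at most $C\ell\sum_ic_i$ times the stated number of evaluations per component. Each coordinate value of the path, requested in chronological order, costs $C\ell$ further operations.
\end{corollary}

\begin{example}
Let $b_i(x)=-x_i+\sum_jS_{ij}\tanh x_j$, where $S$ is any matrix with $\|S\|\le1/2$, and let $a$ be diagonal. Condition \ref{c:diss} holds with $\kappa=3$. In general this diffusion is nonreversible, all pairs of coordinates interact, and the Lipschitz constant for the maximum norm is of order $\sqrt d$. If $S$ has $M$ nonzero entries, then $\pi$ is sampled in expected time $C(d+M)\ln^5(2d/\vep)$. Up to the logarithm, this is the time needed to read $S$.
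\end{example}

Our last theorem shows that the dependence on $d$ and $T$ cannot be improved beyond logarithms. It also shows that component evaluations are not sufficient for Theorem \ref{th:path}-(a).

\begin{theorem}\label{th:lb}
There are absolute constants $c>0$ and $d_0$ with the following property. Let $d\ge d_0$, $\sigma=I$ and $x_0=0$, and let $\mathcal B$ be the class of $144$-Lipschitz drifts with $\sup_x\|b(x)\|\le37\sqrt d$. An algorithm with total variation error at most $1/10$ on the whole class in question makes on average, for some drift of the class, at least
\begin{enumerate}[(i)]
\item $cd$ scalar evaluations, if it samples $\pi$ for the drifts $b(x)=\theta-x$ with $\|\theta\|\le36\sqrt d$;
\item $cdT$ scalar evaluations, if it samples $X$ on $[0,T]$ for $b\in\mathcal B$, where $4\le T\le e^{d/20}$;
\item $cd^{4/3}$ evaluations, if it samples $X$ on $[0,1]$ for $b\in\mathcal B$ from component evaluations only.
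\end{enumerate}
\end{theorem}

\begin{remark}
Unlike \cite{GS}, we do not treat state-dependent $\sigma$ or drifts that are only H\"older continuous. The powers of $\kappa$ and of the logarithms are not claimed to be optimal. If one scalar evaluation is as expensive as the whole vector $b(x)$, our counts bound the information needed about $b$ but need not save time. This can happen for the dense directions $v$ used in Theorem \ref{th:path}-(a).
\end{remark}

\subsection{A truncated multilevel Euler process}
By Condition \ref{c:noise} we may replace $\sigma B$ by $W+W^0$, where $W$ is a standard Brownian motion in $\R^d$ and $W^0$ is an independent Brownian motion with covariance $a-I$.

Fix $\tau>0$, $H>0$ and an integer $N\ge1$. For $0\le n\le N$ let
\[
\delta_n=2^{-n}\tau,\qquad \vr_n(t)=\delta_n\lfloor t/\delta_n\rfloor .
\]
The intervals $[k\delta_n,(k+1)\delta_n)$ are the \emph{cells} of level $n$, and the cells of level $0$ are called \emph{blocks}. Let $\chi_c:\R^d\to\R^d$ project each coordinate onto $[-c,c]$. For a continuous path $x$ and $1\le n\le N$, set
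\[
\Delta_n(t,x)=b\big(x(\vr_n(t))\big)-b\big(x(\vr_{n-1}(t))\big),\qquad
\beta_n(t,x)=\chi_{H\sqrt{\delta_n}}\big(\Delta_n(t,x)\big).
\]
On a cell of level $n$, $\Delta_n$ is constant. It equals either zero or the increment of $b(x(\cdot))$ across the preceding cell of that level. Define
\[
\beta(t,x)=b\big(x(\vr_0(t))\big)+\sum_{n=1}^N\beta_n(t,x).
\]
If no truncation occurs, the sum telescopes to $b(x(\vr_N(t)))$, which is the Euler drift with step $\delta_N$. Our approximating process is the solution of
\begin{equation}\label{Z}
Z(t)=Z(0)+\int_0^t\beta(s,Z)\,ds+W(t)+W^0(t).
\end{equation}
This is an explicit recursion over the cells of level $N$. So it has a unique solution, of the form $Z=\Phi(Z(0),W+W^0)$ with $\Phi$ measurable.

Note that $\beta(t,x)$ depends only on the restriction of $x$ to $[\vr_0(t),t]$. If $b$ is $L$-Lipschitz then, since $\chi_c$ is $1$-Lipschitz,
\begin{equation}\label{betalip}
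\|\beta(t,x)-\beta(t,y)\|\le K\sup_{\vr_0(t)\le s\le t}\|x(s)-y(s)\|,\qquad K=(2N+1)L .
\end{equation}

\section{Exact simulation of the truncated process}\label{sec:sim}
A direct implementation of \eqref{Z} evaluates each component $2^N$ times per block. The following result replaces $2^N$ by a power of $N$. It needs no regularity of $b$.

\begin{proposition}\label{p:sim}
Let $q=1+4H\tau N^{3/2}$. Given $Z(0)$, the solution of \eqref{Z} on $[0,\tau]$ can be sampled exactly in law with, on average, at most $q$ evaluations of each component of $b$. Under Assumption \ref{a:cost}, the expected number of operations is at most $Cq\,(N+\ln(2dq))\sum_ic_i$, plus $CN$ for each value $Z_j(t)$ requested in chronological order.
\end{proposition}

\begin{proof}
{\em Step 1: dividing the noise among the levels.} We construct $Z$ in the form
\begin{equation}\label{decomp}
Z(s)=Z(0)+s\,b(Z(0))+W^0(s)+\sum_{n=1}^NY^n(s),\qquad Y^n(0)=0.
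\end{equation}
Consider the triples $(n,i,I)$, where $1\le n\le N$, $1\le i\le d$, and $I=[t,t+\delta_n)\subset[0,\tau)$ is a cell of level $n$. Order them by $t$, breaking ties in a fixed way. To each triple attach an independent Brownian bridge $\omega$ from $0$ to $0$ of duration $\delta_n$, and a real random variable $G$ to be specified. Set
\[
Y^n_i(s)=Y^n_i(t)+N^{-1/2}\Big(\frac{s-t}{\sqrt{\delta_n}}\,G+\omega(s-t)\Big),\qquad t\le s\le t+\delta_n,
\]
and define
\[
\theta=\sqrt{N\delta_n}\;\beta_{n,i}(t,Z),\qquad\text{so that}\qquad|\theta|\le r_n\doteq H\sqrt N\,\delta_n .
\]
The number $\theta$ is a function of $W^0$, the bridges, and the variables $G$ of triples with left endpoint smaller than $t$.

Suppose that each $G$ has conditional law $\NN(\theta,1)$, given $W^0$, all the bridges and the preceding variables $G$. Then the differences $G-\theta$ are independent standard Gaussians, independent of $W^0$ and of the bridges. Hence
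\[
Y^n(s)=\int_0^s\beta_n(t,Z)\,dt+N^{-1/2}W^n(s),
\]
where $W^1,\dots,W^N$ are independent standard Brownian motions, independent of $W^0$. So \eqref{decomp} solves \eqref{Z} with $W=N^{-1/2}\sum_{n\ge1}W^n$.

{\em Step 2: drawing $G$ without computing $\theta$.} Mark the triples independently, with probability $p_n=r_n$ if $r_n\le1/2$ and $p_n=1$ otherwise. For $r_n\le1/2$, Lemma \ref{l:split} gives
\[
\NN(\theta,1)=(1-r_n)\,\NN(0,1-r_n)+r_n\,Q_{\theta,r_n},
\]
where $Q_{\theta,r_n}$ is a probability measure. For an unmarked triple, draw $G$ from $\NN(0,1-r_n)$. This requires no knowledge of $\theta$. For a marked triple, evaluate $b_i$ at $Z(t)$ and at $Z(\vr_{n-1}(t))$ and compute $\theta$. Then draw $G$ from $Q_{\theta,r_n}$ if $r_n\le1/2$, and from $\NN(\theta,1)$ otherwise.

The preceding variables $G$ are functions of $W^0$, the bridges, and the marks and auxiliary randomness of the preceding triples. The current mark is independent of all of these. So $G$ has the conditional law required in Step 1. Since $p_n\le2r_n$, the expected number of evaluations of $b_i$, including the one at $Z(0)$, is at most
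\[
1+2\sum_{n=1}^N2^np_n\le1+4H\tau N^{3/2}=q .
\]

{\em Step 3: the number of operations.} Generate all the marks in advance from their geometrically distributed gaps. Their number $M$ is a sum of independent Bernoulli variables with mean at most $dq$. The marks determine the times of all evaluations, and we sort these times. As $\EE[M\ln(2+M)]\le Cdq\ln(2dq)$, this preparation takes $C(dN+dq\ln(2dq))$ operations on average.

We then pass through the sorted list and reveal a coordinate $Z_j(s)$ only when it is read. For each pair $(n,j)$ we store the last cell visited, the values of $Y^n_j$ at its two ends, and the last value revealed in it. A later value in the same cell is a single draw from a Brownian bridge. Every marked cell is visited at its left endpoint, and its variable $G$ is drawn just after the evaluations due at that time. Consequently the cells skipped between two visits are all unmarked. If there are $k$ of them, their total increment is a single draw from $\NN(0,k\delta_n(1-r_n)/N)$. The process $W^0_j$ is advanced by one Gaussian draw, because $a$ is diagonal. Thus reading $Z_j(s)$ takes $CN$ operations, and evaluating $b_i$ takes $CNc_i$. By Lemma \ref{l:split}, a draw from $Q_{\theta,r_n}$ has bounded expected cost. Adding these contributions gives the assertion.
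\end{proof}

\begin{remark}\label{r:GS}
The same construction samples the ordinary continuous Euler scheme exactly. Fix an equation as in Corollary \ref{cor:rec}, take $\tau=1$ and $h=2^{-N}$, and omit the truncation. Decide each mark when its cell is reached, with $r_n$ replaced by
\[
r=L\sqrt{N\delta_n}\,\|Z(t)-Z(\vr_{n-1}(t))\|\ge|\theta|,
\]
which is known without evaluating $b$. If $r=0$ there is no mark. For small $h$, the grid values satisfy $\EE\|Z_{k+1}\|^2\le(1-\gamma h)\EE\|Z_k\|^2+O(h)$, where the constants in this remark depend on the equation. Second moments are therefore bounded in time, and $\EE r=O(\sqrt N\delta_n)$. So for $T\ge1$ the path on $[0,T]$ costs $O(T\ln^{3/2}(1/h))$ evaluations on average. With $h$ of order $T^{-2}$, the CLT and the MDP of \cite{GS} thus hold, under their hypotheses on the test function, for an estimator that makes $O(T\ln^{3/2}T)$ drift evaluations instead of more than $T^2$. This variant reduces only the number of evaluations, not the other operations.
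\end{remark}

\section{Some estimates at equilibrium}\label{sec:est}
Condition \ref{c:diss} is assumed throughout this section. We show that, along the stationary solution, truncation is rare for a threshold $H$ that contains no power of $d$.

\begin{theorem}\label{th:incr}
Let $X$ be the stationary solution and let $g:\R^d\to\R$ be $1$-Lipschitz. Then for all $t\ge0$ and $\theta\in\R$,
\begin{equation}\label{incr}
\EE\exp\big(\theta\,[g(X(t))-g(X(0))]\big)\le\exp\big(\lambda^2\kappa^2\theta^2t\big).
\end{equation}
\end{theorem}

For reversible diffusions, such a bound follows from the forward--backward martingale decomposition \cite{LZ}. In our case the antisymmetric part of $\LL$ must be controlled as well. The next lemma does this by establishing a sector condition with a dimension-free constant. For linear drifts, the sector of the generator was determined in \cite{CFMP}.

\begin{lemma}\label{l:sector}
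Suppose in addition that $b$ is smooth, with bounded derivatives of every order $k\ge1$. Then for $\phi,g\in C_b^\infty$,
\[
\Big|\int(\phi\,\LL g-g\,\LL\phi)\,d\pi\Big|\le\lambda\kappa\int\|\nabla\phi\|\,\|\nabla g\|\,d\pi .
\]
\end{lemma}

\begin{proof}
Let $X^x$ be the solution started at $x$, with the same noise for all $x$. Since $\ip{v}{Db\,v}\le-\gamma\|v\|^2$, the first and second variation equations give
\begin{equation}\label{flow}
\|D_xX^x(t)\|\le e^{-\gamma t},\qquad
\|D_x^2X^x(t)\|\le\|D^2b\|_\infty\int_0^te^{-\gamma(t-s)}e^{-2\gamma s}ds\le\frac{\|D^2b\|_\infty}{\gamma}e^{-\gamma t}.
\end{equation}
The higher derivatives have deterministic bounds on bounded time intervals. Therefore
\[
w_t(x,y)=\EE\big[\phi(X^x(t))\,g(X^y(t))\big]
\]
belongs to $C_b^\infty(\R^{2d})$, locally uniformly in $t$, and solves $\partial_tw_t=\mathcal Gw_t$, where
\[
\mathcal G=\LL_x+\LL_y+\sum_{kl}a_{kl}\,\partial_{x_k}\partial_{y_l}.
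\]
Put $\mathcal A=\LL_y-\LL_x$ and $\Lambda(t)=\int(\mathcal Aw_t)(x,x)\,\pi(dx)$. The quantity to be estimated is $\Lambda(0)$. By \eqref{flow}, the first and second derivatives of $w_t$ tend to zero uniformly as $t\to\infty$. As $b$ is $\pi$-integrable, $\Lambda(t)\to0$.

For a smooth function $u(x,y)$, the chain rule shows that $(\mathcal Gu)(x,x)$ is the result of applying $\LL$ to $x\mapsto u(x,x)$. Hence $\int(\mathcal Gu)(x,x)\,\pi(dx)=0$ whenever $u$ and its derivatives grow at most polynomially. We apply this to $u=\mathcal Aw_t$ and obtain
\[
\Lambda'(t)=\int(\mathcal A\mathcal Gw_t)(x,x)\,\pi(dx)=\int\big((\mathcal A\mathcal G-\mathcal G\mathcal A)w_t\big)(x,x)\,\pi(dx).
\]
Differentiation under the integral is allowed because the integrands grow at most polynomially, locally uniformly in $t$. The operators $\LL_x$ and $\LL_y$ commute, and $a$ is constant. So the only terms left in the commutator are those in which the mixed derivative falls on $b$:
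\[
\mathcal A\mathcal G-\mathcal G\mathcal A=\sum_{ij}\big(Db(x)\,a-a\,Db(y)^T\big)_{ij}\,\partial_{x_i}\partial_{y_j}.
\]
The matrix here has norm at most $2\lambda L$. Moreover, $\partial_{x_i}\partial_{y_j}w_t(x,x)=\EE[\xi_i\zeta_j]$, where
\[
\xi=(D_xX^x(t))^T\nabla\phi(X^x(t)),\qquad\zeta=(D_xX^x(t))^T\nabla g(X^x(t)).
\]
By \eqref{flow} and the invariance of $\pi$,
\[
|\Lambda'(t)|\le2\lambda Le^{-2\gamma t}\int P_t\big(\|\nabla\phi\|\|\nabla g\|\big)\,d\pi=2\lambda Le^{-2\gamma t}\int\|\nabla\phi\|\|\nabla g\|\,d\pi .
\]
Integration over $t\in(0,\infty)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:incr}]
Suppose first that $b$ is as in Lemma \ref{l:sector} and that $g\in C_b^\infty$. We use the exponential weights of Davies \cite{Dav}. Let $u=u_t=e^{-\theta g}P_t(e^{\theta g})$, a positive function in $C_b^\infty$. The left side of \eqref{incr} equals $\int u_t\,d\pi$, we have $u_0=1$, and
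\[
\partial_tu=\LL u+\theta\ip{\nabla g}{a\nabla u}+\theta u\,\LL g+\tfrac12\theta^2u\ip{\nabla g}{a\nabla g}.
\]
For $\phi,\psi\in C_b^\infty$, the identity $\int\LL(\phi\psi)\,d\pi=0$ reads
\[
\int\big(\phi\LL\psi+\psi\LL\phi+\ip{\nabla\phi}{a\nabla\psi}\big)\,d\pi=0.
\]
Using it for the pairs $(u,u)$ and $(u^2,g)$, and then Lemma \ref{l:sector}, we get
\begin{align*}
\frac{d}{dt}\int u^2d\pi
&=-\int\ip{\nabla u}{a\nabla u}\,d\pi+\theta\int\big(u^2\LL g-g\LL(u^2)\big)\,d\pi+\theta^2\int u^2\ip{\nabla g}{a\nabla g}\,d\pi\\
&\le\int\big(-\|\nabla u\|^2+2|\theta|\lambda\kappa\,u\|\nabla u\|+\lambda\theta^2u^2\big)\,d\pi
\le2\lambda^2\kappa^2\theta^2\int u^2d\pi .
\end{align*}
Gronwall's lemma and the Cauchy--Schwarz inequality give \eqref{incr}.

In general, let $\tilde b$ be a mollification of $b$. It satisfies Condition \ref{c:diss} with the same constants, and it satisfies the hypothesis of Lemma \ref{l:sector}. Solutions for $b$ and $\tilde b$ with the same noise and the same starting point stay within $\|b-\tilde b\|_\infty/\gamma$ of each other. Sending the starting time to $-\infty$ gives a coupling of the stationary solutions with the same bound. Finally, $g$ is a locally uniform limit of $1$-Lipschitz functions in $C_b^\infty$. Fatou's lemma extends \eqref{incr} to $b$ and $g$.
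\end{proof}

For the rest of this section and in Section \ref{sec:pf-inv}, the parameters of \eqref{Z} are
\begin{equation}\label{par}
\varsigma=\sqrt2\,\lambda\kappa L,\qquad H=2\varsigma\sqrt N,\qquad\tau=\frac{\gamma}{18K^2},\qquad K=(2N+1)L .
\end{equation}
In particular $L\le K/3$ and $K\tau\le1/2$.

\begin{lemma}\label{l:rho}
Let $X$ be the stationary solution, and put $\rho(t)=\beta(t,X)-b(X(t))$. Then for all $t\ge0$,
\[
\EE\|\rho(t)\|^2\le\bar\rho^{\,2}\doteq\lambda^2\kappa^2\gamma\,d\,2^{-N}.
\]
\end{lemma}

\begin{proof}
Each $b_i$ is $L$-Lipschitz. By Theorem \ref{th:incr}, an increment $\xi$ of $b_i(X(\cdot))$ over a time at most $\delta$ satisfies $\EE\xi^2\le\varsigma^2\delta$ and $\PP(|\xi|>v)\le2e^{-v^2/(2\varsigma^2\delta)}$. Since $H^2/(2\varsigma^2)=2N$,
\[
\EE\big[(|\xi|-H\sqrt\delta)_+^2\big]\le\int_0^\infty4v\,e^{-2N}e^{-v^2/(2\varsigma^2\delta)}dv=4\varsigma^2\delta\,e^{-2N}.
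\]
Now $\rho(t)=b(X(\vr_N(t)))-b(X(t))-\sum_{n=1}^N(\Delta_n-\beta_n)(t,X)$. Minkowski's inequality gives
\[
\big(\EE\|\rho(t)\|^2\big)^{1/2}\le\varsigma\sqrt{d\delta_N}+2\varsigma e^{-N}\sum_{n=1}^N\sqrt{d\delta_n}\le6\varsigma\sqrt{d\tau}\,2^{-N/2}.
\]
It remains to note that $36\varsigma^2\tau=4\lambda^2\kappa^2\gamma/(2N+1)^2\le\lambda^2\kappa^2\gamma$.
\end{proof}

\section{Upper bounds}\label{sec:ub}
\subsection{Proof of Theorem \ref{th:inv}}\label{sec:pf-inv}
Far from equilibrium the truncation may be active, and $\beta$ need not be dissipative. During an initial period we compensate for this at the end of each block. A \emph{corrected step} from $z$ solves \eqref{Z} on $[0,\tau]$ with $Z(0)=z$, takes an independent time $U$ uniform on $[0,\tau)$, and returns
\begin{equation}\label{corr}
z'=Z(\tau)+\tau\big[b(Z(U))-\beta(U,Z)\big].
\end{equation}
This requires $N+2$ further evaluations of each component, at the times $\vr_0(U),\dots,\vr_N(U),U$. These times can be drawn before the block is simulated.

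\begin{lemma}\label{l:contr}
Let $X$ be the stationary solution driven by the same noise $W+W^0$ as $Z$. Suppose that $(z,X(0))$ is square integrable and independent of this noise and of $U$. Then
\[
\EE\|z'-X(\tau)\|^2\le(1-\gamma\tau)\,\EE\|z-X(0)\|^2+18\tau^2\bar\rho^{\,2}.
\]
\end{lemma}

\begin{proof}
For a function $f$ on $[0,\tau]$, write $\|f\|_\tau=(\tau^{-1}\int_0^\tau\|f\|^2dt)^{1/2}$. Let
\[
e=Z-X,\qquad M=\sup_{t\le\tau}\|e(t)\|,\qquad V=K\|e(0)\|+\|\rho\|_\tau,\qquad V'=KM+\|\rho\|_\tau .
\]
The noise cancels in $e$, so $\dot e=\beta(\cdot,Z)-\beta(\cdot,X)+\rho$. By \eqref{betalip}, $\|\dot e\|_\tau\le V'$. Hence $M\le\|e(0)\|+\tau V'$ and $V'\le V+K\tau V'$, which gives $V'\le2V$. Put $f(t)=b(Z(t))-b(X(t))$ and $c(t)=b(Z(t))-\beta(t,Z)=f(t)-\dot e(t)$. As $L\le K/3$,
\[
\|e(t)-e(0)\|\le2\tau V,\qquad\|f(t)\|\le LM\le\tfrac23V,\qquad\|c\|_\tau\le\tfrac83V .
\]
Adding and subtracting $b(X(t)+e(0))$ in $f(t)$, we obtain from Condition \ref{c:diss}
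\[
\ip{e(0)}{f(t)}\le-\gamma\|e(0)\|^2+L\|e(0)\|\,\|e(t)-e(0)\|\le-\gamma\|e(0)\|^2+\tfrac23\tau V^2 .
\]
By \eqref{corr},
\[
z'-X(\tau)=e(0)+\int_0^\tau f\,dt+\Big(\tau c(U)-\int_0^\tau c\,dt\Big).
\]
Given the two paths, the last bracket has mean zero and second moment at most $\tau^2\|c\|_\tau^2$. Consequently
\begin{align*}
\EE\big[\|z'-X(\tau)\|^2\,\big|\,X,Z\big]
&\le(1-2\gamma\tau)\|e(0)\|^2+\big(\tfrac43+\tfrac49+\tfrac{64}9\big)\tau^2V^2\\
&\le(1-2\gamma\tau+18K^2\tau^2)\|e(0)\|^2+18\tau^2\|\rho\|_\tau^2 .
\end{align*}
Since $18K^2\tau=\gamma$, the assertion follows from Lemma \ref{l:rho}.
\end{proof}

The algorithm makes $k=\lceil N/(\gamma\tau)\rceil$ corrected steps from $x_0$ and arrives at a point $z_k$. It then solves \eqref{Z} from $z_k$ on $[0,\tau+T]$, without corrections, and returns $(Z(\tau+t))_{0\le t\le T}$. Every block is simulated by Proposition \ref{p:sim}. That simulation is exact in law, so in estimating the error we may drive all the steps by the noise of one stationary solution $X$.

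Invariance of $\pi$ and Condition \ref{c:diss} give
\[
0=\int\LL\big(\|\cdot-x_0\|^2\big)\,d\pi\le-\gamma\int\|x-x_0\|^2\,\pi(dx)+\|b(x_0)\|^2/\gamma+\lambda d ,
\]
so that $\EE\|x_0-X(0)\|^2\le\lambda\bar d/\gamma$. Iterating Lemma \ref{l:contr}, we find that $\zeta=z_k-X(k\tau)$ satisfies
\begin{equation}\label{zeta}
\EE\|\zeta\|^2\le e^{-N}\lambda\bar d/\gamma+18\tau\bar\rho^{\,2}/\gamma .
\end{equation}

We now pass to total variation. Move the origin of time to $k\tau$, and let
\[
\hat X(t)=X(t)+(1-t/\tau)_+\,\zeta .
\]
This process starts at $z_k$ and equals $X$ from time $\tau$ on. Its drift is $\alpha(t)=b(X(t))-\tau^{-1}\zeta1_{\{t<\tau\}}$. By \eqref{betalip} and $K\le1/\tau$,
\[
\|\alpha(t)-\beta(t,\hat X)\|\le\|\rho(t)\|+2\tau^{-1}\|\zeta\|1_{\{t<\tau\}} .
\]
We have $1/(\gamma\tau)=18(2N+1)^2\kappa^2$ and $(2N+1)^2e^{-N}\le C2^{-N}$. So Lemma \ref{l:rho} and \eqref{zeta} yield
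\[
\EE\int_0^{\tau+T}\|\alpha(t)-\beta(t,\hat X)\|^2dt\le2(\tau+T)\bar\rho^{\,2}+\frac8\tau\,\EE\|\zeta\|^2\le C\kappa^2\bar d\,(1+\gamma T)\,2^{-N}.
\]
For a suitable $N=\lceil C\ell\rceil$, the right side is at most $4\vep^2$. By Lemma \ref{l:tv}, the laws of $Z$ and $\hat X$ on $[0,\tau+T]$ are then within total variation distance $\vep$. Restricting both to $[\tau,\tau+T]$ proves the error bound.

It remains to count. By \eqref{par}, $H\tau N^{3/2}\le\lambda$, so $q\le C$ in Proposition \ref{p:sim}. One evaluation per component is needed to compute $\bar d$. Thus each component is evaluated on average at most
\[
1+k\,(q+N+2)+q\,(1+\lceil T/\tau\rceil)\le C\kappa^2\big(N^4+\gamma TN^2\big)
\]
times, which is \eqref{count}. \qed

\subsection{Proof of Theorem \ref{th:path}}
Let $\tau=T/m$, so that $L\tau\le1$ and $LR\tau^{3/2}\le1$. For an integer $N$ to be chosen, put
\[
u=\ln(16dm2^N/\vep),\qquad H_0=(1+\sqrt{2\lambda u})/\tau .
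\]
There are fewer than $m2^{N+1}$ cells of levels $0,\dots,N$ in $[0,T]$. Within a cell of level $n$, a given coordinate of $W+W^0$ moves more than $\sqrt{2\lambda u\delta_n}$ from its value at the left endpoint with probability at most $2e^{-u}$. The probability that this happens for some cell and some coordinate is at most $\vep/4$. Both norms $|x|_*$ are bounded by $\max_i|x_i|$. So there is an event $E$ of probability at least $1-\vep/2$ on which
\begin{equation}\label{mod}
|b(X(s))-b(X(t))|_*\le L\big(R\delta_n+\sqrt{2\lambda u\delta_n}\big)\le H_0\sqrt{\delta_n}
\end{equation}
for every such cell $[t,t+\delta_n)$ and every $s\in[t,t+\delta_n]$.

In case (b) take $H=H_0$. On $E$, no truncation occurs in $\beta(\cdot,X)$.

In case (a) take $H=\sqrt{2u}\,H_0$. Draw a uniformly distributed orthonormal basis $v_1,\dots,v_d$, independent of $X$, and let $\chi_c$ truncate the coordinates in this basis. The law of $W$ is rotation invariant, so Proposition \ref{p:sim} applies in the new coordinates, where a component evaluation is the scalar evaluation $\ip{v_i}{b(x)}$. For a fixed vector $y$, the standard bound on spherical caps gives
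\[
\PP\big(|\ip{v_i}{y}|>\sqrt{2u}\,\|y\|/\sqrt d\big)\le2e^{-u}.
\]
We apply it, conditionally on $X$, to every $i$ and to the increment of $b(X(\cdot))$ across every cell. Together with \eqref{mod}, it shows that no truncation occurs on $E$, outside a further event of probability at most $\vep/4$.

In both cases, with probability at least $1-3\vep/4$, the bound \eqref{mod} holds and $\beta(t,X)=b(X(\vr_N(t)))$ for all $t<T$. Since $\|y\|^2\le d|y|_*^2$, on this event
\[
\int_0^T\|b(X(t))-\beta(t,X)\|^2dt\le dTH_0^2\delta_N=dm\,(1+\sqrt{2\lambda u})^2\,2^{-N}.
\]
For a suitable $N=\lceil C\ell\rceil$ this is at most $\vep^2/4$. Lemma \ref{l:tv} with $\eta=\vep/2$ then bounds the total variation error by $3\vep/4+\vep/4$. In case (a) the lemma is applied for each fixed basis, and the resulting bounds are averaged. Finally $u\le C\ell$, so $q\le C\ell^{5/2}$ in case (a) and $q\le C\ell^2$ in case (b). Applying Proposition \ref{p:sim} to each of the $m$ blocks gives the stated counts. \qed

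\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:avg}]
By Theorem \ref{th:inv}, it suffices to prove the bound without $\vep$ for the stationary solution. Start the diffusion from $x_0$ at time $-S$. If $B$ is replaced by $B+\int_{-S}^\cdot\psi\,ds$, then by dissipativity $X(t)$ changes by at most $\sqrt\lambda\int_{-S}^te^{-\gamma(t-s)}\|\psi(s)\|\,ds$. So $n^{-1}\sum_kf_k(X(k/\gamma))$ changes by at most
\[
\frac{\sqrt\lambda}{n}\int_{-S}^\infty w(s)\|\psi(s)\|\,ds,\qquad w(s)=\sum_{k=1}^ne^{-(k-\gamma s)}1_{\{\gamma s\le k\}} .
\]
As $w\le2$ and $\int w\le n/\gamma$, this is at most $(2\lambda/(n\gamma))^{1/2}\|\psi\|_{L^2}$. The Gaussian concentration inequality states that a functional which is $c$-Lipschitz along Cameron--Martin shifts deviates from its mean by more than $u$ with probability at most $2e^{-u^2/(2c^2)}$. We apply it and let $S\to\infty$. The values $X(k/\gamma)$ converge in $L^2$ to those of the stationary solution, and the bound follows.
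\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rec}]
Let $y(x)=\gamma\|x\|^2/(2\lambda)$. Direct computation gives
\[
\LL e^{y}\le\gamma(2Ad-y)e^y\le\gamma e^{2Ad}.
\]
Hence $e^{y(X(t))}+\gamma e^{2Ad}(T-t)$ is a nonnegative supermartingale on $[0,T]$. With $v=\ln(4(1+\gamma T)/\vep)\ge1$, the maximal inequality yields $\PP(\sup_{t\le T}y(X(t))>2Ad+v)\le\vep/4$. Outside this event, $X$ stays in the ball $\|x\|^2\le6\lambda Adv/\gamma$. The recurrence condition at $x=b(0)/(2L)$ gives $\|b(0)\|^2\le4LAd$. So on that ball $\|b(x)\|/\sqrt d\le R=C\sqrt{L\kappa Av}$. Since $(LR)^{2/3}\le CL(\kappa Av)^{1/3}$, Theorem \ref{th:path}-(a) gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:time}]
In both algorithms $N+\ln(2dq)\le C\ell$. The claim follows by summing the operation counts of Proposition \ref{p:sim} over the blocks. The $N+2$ further evaluations in \eqref{corr} are inserted in the sorted list of times, and each costs at most $CN\sum_ic_i$ operations.
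\end{proof}

\section{Lower bounds - Theorem \ref{th:lb}}\label{sec:lb}
In this section the noise is $W$, and $o(1)$ refers to $d\to\infty$. Parts (i) and (ii) rest on a standard fact about linear measurements.

\begin{lemma}\label{l:meas}
Let $\theta\sim\NN(0,18^2I_n)$. If $\hat\theta$ is computed from independent randomness and at most $n/2$ adaptively chosen linear functionals of $\theta$, then $\PP(\|\hat\theta-\theta\|^2\le81n)\le e^{-n/32}$.
\end{lemma}

\begin{proof}
Condition on the randomness and on the answers. By induction on the number of measurements, the projection of $\theta$ onto the orthogonal complement of the measured directions is still a centered Gaussian with covariance $18^2I$. This complement has dimension at least $k=\lceil n/2\rceil$. A noncentral chi-square variable stochastically dominates the central one, so the probability in question is at most $\PP(\chi^2_k\le k/2)\le e^{-k/16}$.
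\end{proof}

We use the lemma as follows. Let $b_\theta$ depend affinely on $\theta\in\R^n$, where $n\ge d-1$, so that a scalar evaluation reveals one linear functional of $\theta$. Suppose that $b_\theta$ is in the class with probability $1-o(1)$ under the Gaussian law of the lemma. Suppose also that, uniformly over such $\theta$, a statistic $\hat\theta$ of an exact sample satisfies
\begin{equation}\label{recover}
\PP_\theta\big(\|\hat\theta-\theta\|^2\le81n\big)\ge0.9-o(1).
\end{equation}
If an algorithm had error at most $1/10$ and made at most $n/20$ evaluations on average, we could stop it after $\lfloor n/2\rfloor$ evaluations and apply $\hat\theta$ to its output. By Markov's inequality, the event in \eqref{recover} would then have probability at least $0.7-o(1)$. This contradicts Lemma \ref{l:meas}. So more than $n/20$ evaluations are needed.

\medskip\noindent{\em Proof of (i).} Here $n=d$ and $\pi=\NN(\theta,\frac12I)$. The sample itself satisfies \eqref{recover} by Markov's inequality, and $\PP(\|\theta\|>36\sqrt d)\le e^{-d/2}$.

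\medskip\noindent{\em Proof of (ii).} Let $\psi(v)=\min\{1,(2-4|v|)_+\}$. This function is $4$-Lipschitz, equals $1$ for $|v|\le1/4$, and vanishes for $|v|\ge1/2$. Let $p=\lfloor T/2\rfloor$, $n=p(d-1)$, and $\theta=(\theta_1,\dots,\theta_p)$ with $\theta_j\in\R^{d-1}$. For $x=(x_1,x')\in\R\times\R^{d-1}$, put
\[
b_\theta(x)=\Big(\sqrt d,\ \sum_{j=1}^p\psi\big(x_1/\sqrt d-j\big)\,\theta_j\Big).
\]
With probability at least $1-pe^{-d/2}$ we have $\|\theta_j\|\le36\sqrt d$ for all $j$, and then $b_\theta\in\mathcal B$.

The first coordinate is $X_1(t)=\sqrt d\,t+W_1(t)$. Let $S_j$ be the time at which it first hits $j\sqrt d$. Let $E$ be the event that $S_p\le T-1$ and that $|W_1(S_j+t)-W_1(S_j)|\le\sqrt d/8$ for all $t\le1/8$ and $j\le p$. Since $4\le T\le e^{d/20}$,
\[
\PP(E^c)\le e^{-Td/32}+2pe^{-d/16}=o(1).
\]
On $E$, the drift of $X'$ equals $\theta_j$ throughout $[S_j,S_j+1/8]$. Define $\hat\theta_j=8(X'(S_j+1/8)-X'(S_j))$ if $S_p\le T-1$, and $\hat\theta=0$ otherwise. On $E$,
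\[
\hat\theta_j-\theta_j=8\big(W'(S_j+1/8)-W'(S_j)\big),
\]
where $W'$ consists of the last $d-1$ coordinates of $W$. The squared norms of the right sides have total mean $8n$. Markov's inequality gives \eqref{recover}, and $n/20\ge cdT$.

\medskip\noindent{\em Proof of (iii).} Let $e_1,\dots,e_d$ be the standard basis, $w=8d^{1/6}$ and $b^0=\sqrt d\,e_1$. For $2\le i\le d$ and $1\le j\le\sqrt d/(2w)$, put
\[
b^{ij}(x)=b^0+w\,\psi(x_1/w-j)\,e_i .
\]
All these drifts lie in $\mathcal B$, and the number $n$ of pairs $(i,j)$ is of order $d^{4/3}$. A component evaluation distinguishes $b^0$ from at most one $b^{ij}$. Suppose that the algorithm makes at most $n/10$ evaluations on average when the drift is $b^0$. Then, for some pair $(i,j)$, its runs on $b^0$ and on $b^{ij}$ with the same randomness coincide with probability at least $9/10$. The laws of the two diffusions on $[0,1]$ would then be within total variation distance $3/10$.

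To see that this is false, let $S$ be the time at which $X_1$ first hits $jw$, and let $\delta=d^{-1/3}=w/(8\sqrt d)$. With probability $1-o(1)$, we have $S+\delta\le1$ and $|X_1-jw|\le w/4$ throughout $[S,S+\delta]$. On this event, the statistic $(X_i(S+\delta)-X_i(S))/\sqrt\delta$ equals a standard Gaussian variable under $b^0$, and the same variable plus $w\sqrt\delta=8$ under $b^{ij}$. Comparing it with $4$ shows that the distance exceeds $0.9$ for large $d$. \qed

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{theorem}{0}
\setcounter{equation}{0}

In the first lemma it is important that the common part of the laws $\NN(\theta,1)$ is itself Gaussian. This is what allows a long run of unmarked cells to be crossed in a single draw.

\begin{lemma}\label{l:split}
Let $0<r\le1/2$ and $|\theta|\le r$. Then $\NN(\theta,1)=(1-r)\,\NN(0,1-r)+r\,Q_{\theta,r}$ for a probability measure $Q_{\theta,r}$. It can be sampled in an expected number of operations bounded by an absolute constant.
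\end{lemma}

\begin{proof}
At the point $\theta+y$, the density of $(1-r)\NN(0,1-r)$ with respect to $\NN(\theta,1)$ is $e^{-v(y)}$, where
\[
v(y)=-\tfrac12\ln(1-r)+\frac{ry^2+2\theta y+\theta^2}{2(1-r)} .
\]
The first term lies in $[r/2,r]$. The second has minimum $-\theta^2/(2r)\ge-r/2$, and it is at most $r(y^2+2|y|+r)$. Hence $0\le v(y)\le3r(1+y^2)$. It follows that $Q_{\theta,r}$ is the law of $\theta+Y$, where $Y$ has the probability density
\[
r^{-1}\big(1-e^{-v(y)}\big)\varphi(y)\le3(1+y^2)\varphi(y)
\]
and $\varphi$ is the standard Gaussian density. The right side is $6$ times the equal mixture of $\varphi(y)$ and $y^2\varphi(y)$. The latter is the density of the length of a standard Gaussian vector in $\R^3$, given a random sign. Rejection sampling from this mixture takes $6$ trials on average.
\end{proof}

The second lemma is the usual combination of Girsanov's theorem and Pinsker's inequality.

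\begin{lemma}\label{l:tv}
On a filtered space on which $(W,W^0)$ is a Brownian motion with the law described in Section \ref{sec:frame}, let
\[
\hat X(t)=\hat X(0)+\int_0^t\alpha(s)\,ds+W(t)+W^0(t)
\]
be adapted, with $\alpha$ progressively measurable. Suppose that $J=\int_0^T\|\alpha(t)-\beta(t,\hat X)\|^2dt$ is a.s.\ finite. Let $Z$ solve \eqref{Z} with $Z(0)$ distributed as $\hat X(0)$. Then for every $\eta>0$ the laws on $C([0,T],\R^d)$ satisfy
\[
\tv\big(\mathrm{Law}(\hat X),\mathrm{Law}(Z)\big)\le\PP(J>\eta^2)+\tfrac12\big(\EE[J\wedge\eta^2]\big)^{1/2}.
\]
Letting $\eta\to\infty$, the distance is also at most $\frac12(\EE J)^{1/2}$.
\end{lemma}

\begin{proof}
Let $v=\alpha-\beta(\cdot,\hat X)$ and $S=T\wedge\inf\{t:\int_0^t\|v\|^2ds>\eta^2\}$. By Novikov's criterion,
\[
\frac{d\mathbb Q}{d\PP}=\exp\Big(-\int_0^S\ip{v}{dW}-\frac12\int_0^S\|v\|^2ds\Big)
\]
defines a probability measure. Put $\tilde W=W+\int_0^{\cdot\wedge S}v\,ds$. Under $\mathbb Q$, the triple $(\hat X(0),\tilde W,W^0)$ has the law that $(\hat X(0),W,W^0)$ has under $\PP$. So $\tilde Z=\Phi(\hat X(0),\tilde W+W^0)$ has the law of $Z$ under $\mathbb Q$. On $\{J\le\eta^2\}$ we have $S=T$, and then $\tilde Z=\hat X$ by uniqueness for \eqref{Z}. The distance is therefore at most $\PP(J>\eta^2)+\tv(\PP,\mathbb Q)$. The relative entropy of $\PP$ with respect to $\mathbb Q$ is $\frac12\EE[J\wedge\eta^2]$, and Pinsker's inequality completes the proof.
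\end{proof}

\end{document}
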